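\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}

\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{\small\bf WIMAN--VALIRON THEORY, HOLOMORPHIC HULLS AND\\
THE ALGEBRAICITY OF BIHOLOMORPHISMS OF TIAN--YAU MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the 1970s, Kobayashi, Ochiai and Sakai showed that an equidimensional holomorphic map of maximal rank from an algebraic variety to a variety of logarithmic general type is rational. This fails for log Calabi--Yau varieties, some of which are Oka manifolds. We prove that it remains true for biholomorphisms, provided the boundary is smooth and the source is affine. Let $D$ be a smooth ample divisor in a projective manifold $Z$ of dimension $n\ge2$, and suppose that a positive multiple of $K_Z+D$ has a nonzero section. Then every biholomorphism from a smooth affine variety onto $Z\setminus D$ is algebraic. Consequently the complex manifold $Z\setminus D$ determines the pair $(Z,D)$ and has only finitely many automorphisms. For example, every holomorphic automorphism of the complement of a smooth hypersurface of degree $n+1$ in $\PP^n$ is projective linear. The proof rests on a covering theorem of Wiman--Valiron type for holomorphic hulls.
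\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

A biholomorphism between projective varieties is algebraic. For affine varieties this is false, as the shears of $\C^n$ and $(\C^*)^n$ show, and the classical positive result comes from value distribution theory. Throughout the paper, $Z$ is a connected complex projective manifold of dimension $n\ge2$, $D\subset Z$ is a smooth ample divisor, and
\[
Y:=Z\setminus D .
\]
If $K_Z+D$ is big, then every holomorphic map of maximal rank from an $n$-dimensional variety to $Y$ is rational. This is F.~Sakai's logarithmic version \cite{Sakai1,Sakai2} of the theorem of Kobayashi and Ochiai \cite{KO}; see also \cite{CG}. It applies to hypersurfaces of degree at least $n+2$ in $\PP^n$, and it comes from a volume form of negative Ricci curvature.

The first case left out is $K_Z+D=0$. Then $Y$ is the complement of a smooth anticanonical divisor in a Fano manifold, and it carries the complete Ricci-flat metric of Tian and Yau \cite{TY}. Negative curvature is no longer available. Indeed, the complement of a smooth plane cubic is dominable by $\C^2$ (Buzzard and Lu \cite{BL}), and it is even an Oka manifold (Xie \cite{Xie}). So transcendental maps of maximal rank do exist, and two questions remain. Can a \emph{biholomorphism} from an affine variety onto $Y$ be transcendental? Does the complex manifold $Y$ determine the pair $(Z,D)$?

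The closest result that we have found in the literature is due to Wang \cite{Wang}. It says that if $H\subset\PP^n$ is a smooth connected hypersurface, then every smooth projective compactification of the complex manifold $\PP^n\setminus H$ by a smooth connected divisor is isomorphic to $\PP^n$. For the related problem of describing the \emph{algebraic} automorphisms of hypersurface complements, see \cite{CPPZ,Pukhlikov}.

We answer both questions in every dimension, assuming only that $Y$ has nonnegative logarithmic Kodaira dimension:
\begin{equation}\label{kappa}
H^0\big(Z,m(K_Z+D)\big)\neq0\quad\text{for some } m\ge1 .
\end{equation}
The answer is reached through two theorems on holomorphic hulls.

\subsection*{Hulls of tubes along the divisor}

Fix a Hermitian metric of positive curvature on $\OO(D)$ in which the canonical section $1_D$ has norm at most $1/e$. Set
\[
\sigma:=-\log\|1_D\|\ge1,\qquad V_t:=\{y\in Y~|~\sigma(y)\le t\}.
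\]
The compact sets $V_t$ exhaust $Y$. The \emph{hull} of a compact set $K\subset Y$ is
\[
\widehat K:=\{y\in Y~|~|f(y)|\le\max\nolimits_K|f|\ \text{ for all } f\in\OO(Y)\},
\]
where $\OO(Y)$ is the algebra of holomorphic functions. A \emph{boundary chart} is a system of holomorphic coordinates $(z,\zeta)\in\C\times\C^{n-1}$ on an open subset of $Z$, in which $D=\{z=0\}$ and whose range contains $\{|z|\le1,\ |\zeta|\le4\}$. In such a chart we consider the tubes
\[
\Theta(b,\delta):=\{|z|=e^{-b},\ |\zeta|\le\delta\}\subset Y .
\]

\begin{thm}\label{tube}
Fix a boundary chart and $\delta\in(0,1]$. There is a constant $r_0$ such that the hull of $\Theta(b,\delta)$ contains $V_{b-r_0}$ for all sufficiently large $b$.
\end{thm}

This theorem does not use \eqref{kappa}. It is proved in Section \ref{sec2}.

\subsection*{A covering theorem and the algebraicity of biholomorphisms}

Let $X$ be a smooth connected affine variety of dimension $n$, and choose a finite morphism $\pi:X\to\C^n$. For a holomorphic map $\Phi:X\to Y$ we set
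\[
U_s:=\{x\in X~|~|\pi(x)|\le e^s\},\qquad R(s):=\max_{U_s}\,\sigma\circ\Phi .
\]
By definition, $\Phi(U_s)\subset V_{R(s)}$. For transcendental maps there is an inclusion in the opposite direction, once we pass to hulls.

\begin{thm}\label{covering}
Assume \eqref{kappa}, and let $\Phi:X\to Y$ be locally biholomorphic and not algebraic. Then $R(s)/s\to\infty$, and there are a constant $r$ and a sequence $s_j\to\infty$ such that the hull of $\Phi(U_{2s_j})$ contains $V_{R(s_j)-r}$.
\end{thm}

An open set $\Omega\subset Y$ is called \emph{Runge} if $\OO(Y)$ is dense in $\OO(\Omega)$. Our main theorem is the following.

\begin{thm}\label{main}
Assume \eqref{kappa}, and let $X$ be a smooth connected affine variety of dimension $n$. Then every injective holomorphic map $X\to Y$ with Runge image is algebraic. In particular, every biholomorphism $X\to Y$ is an isomorphism of algebraic varieties.
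\end{thm}

Both theorems are proved in Section \ref{sec4}. Near a point where $\sigma\circ\Phi$ is maximal, a transcendental map winds around $D$. The form given by \eqref{kappa} keeps the Jacobian of $\Phi$ from being too small, so the image has a certain thickness, although this may tend to zero. The three circles inequality improves it to a fixed thickness at the level of hulls. This produces a tube, and Theorem \ref{tube} applies.

The method draws on several classical ideas. The analysis near maximum points is that of Wiman and Valiron \cite{Hayman}, and our use of Jensen's formula there follows the subharmonic version of Bergweiler, Rippon and Stallard \cite{BRS}. The thickness estimate is a variant of the lemma on the logarithmic derivative in the equidimensional theory of Carlson and Griffiths \cite{CG}. Comparing growth along different fibres by convexity goes back to Hartogs and Lelong (see \cite{LG}). We also use a local form of Gromov's sprays \cite{Gromov}.

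\subsection*{Automorphisms and compactifications}

In Section \ref{sec5} we deduce

\begin{cor}\label{pairs}
Assume \eqref{kappa}.
\begin{itemize}
\item[\rm(i)] If $D'$ is a smooth ample divisor in a projective manifold $Z'$, then every biholomorphism $Z'\setminus D'\to Y$ extends to an isomorphism $(Z',D')\to(Z,D)$.
\item[\rm(ii)] The group of holomorphic automorphisms of $Y$ equals $\Aut(Z,D)$, and it is finite.
\item[\rm(iii)] No Runge open subset of $Y$ is biholomorphic to $\C^n$.
\end{itemize}
\end{cor}

\begin{cor}\label{hyper}
Let $H,H'\subset\PP^n$ be smooth hypersurfaces, with $n\ge2$ and $\deg H\ge n+1$. Then every biholomorphism $\PP^n\setminus H'\to\PP^n\setminus H$ is the restriction of a projective linear transformation.
\end{cor}

The new case of Corollary \ref{hyper} is $\deg H=n+1$. Together with Wang's theorem, it shows that $(\PP^n,H)$ is then the only smooth projective compactification of the complex manifold $\PP^n\setminus H$ by a smooth connected divisor.

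Theorem \ref{main} fails if we drop \eqref{kappa}, the smoothness of $D$, the affineness of $X$ or the Runge condition. For the last two, counterexamples come from a Riemann--Hilbert correspondence; see Section \ref{sec52}.

\vspace{3mm}

Section \ref{sec2} concerns the geometry of $Y$ near $D$. Section \ref{sec3} studies a transcendental map near its maximum points. Section \ref{sec4} combines the two and proves Theorems \ref{covering} and \ref{main}. Section \ref{sec5} treats the corollaries and the counterexamples. The Appendix proves the thickness estimate, which is the only step in the proof of Theorem \ref{main} that uses \eqref{kappa}.

\section{Hulls of tubes along a smooth ample divisor}\label{sec2}

Section \ref{sec21} fixes a metric on $Y$ and recalls the three circles inequality. Section \ref{sec22} proves Theorem \ref{tube}. In Section \ref{sec23} we construct a holomorphic family of small displacements of $Y$.

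The letters $c$ and $C$ denote positive constants which may change from line to line. The letter $u$ always denotes the modulus of a holomorphic function on $Y$, and
\[
M_u(t):=\max_{V_t}u .
\]
By the maximum principle, this maximum is attained on $\{\sigma=t\}$. Since $D$ is ample and $n\ge2$, the divisor $D$ is connected.

\subsection{The logarithmic metric and three circles}\label{sec21}

{\bf The logarithmic metric.} The form $\beta:=i\partial\bar\partial\sigma$ extends to a K\"ahler form on $Z$. In a boundary chart we put $w:=-\log z$, so that
\begin{equation}\label{sigma}
\sigma=\re w+\varphi(z,\zeta)
\end{equation}
with $\varphi$ smooth across $D$. Fix a Hermitian metric on the vector bundle $T_Z(-\log D)$, and let $g$ be its restriction to $Y$. On the part $\{0<|z|\le1,\ |\zeta|\le4\}$ of a boundary chart, $g$ is uniformly equivalent to $|dw|^2+|d\zeta|^2$. In particular $|d\sigma|_g$ is bounded.

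On a tangent vector $a\,\partial_w+a'\cdot\partial_\zeta$, the Hermitian form $\beta$ is at least $c|a'|^2$, and $\partial\sigma$ takes the value $a/2+O(|z||a|+|a'|)$. Since $\sigma\ge1$, and since $\beta$ is comparable to $g$ on compact subsets of $Y$, we get
\begin{equation}\label{sigmasquare}
i\partial\bar\partial(\sigma^2)=2\sigma\beta+2i\,\partial\sigma\wedge\bar\partial\sigma\ \ge\ c\,g\qquad\text{on } Y .
\end{equation}

\noindent{\bf Three circles.} We use Hadamard's inequality in the following form.

\begin{lem}\label{three}
Let $\theta\mapsto(s_\theta,\alpha_\theta)$ be an affine map $[0,1]\to\mathbb R^2$. Let $F$ be a continuous plurisubharmonic function on an open subset of $\C^p\times\C^{p'}$ which contains the sets
\[
\{(z,a)~|~|z|=e^{s_\theta},\ |a|\le e^{\alpha_\theta}\},\qquad 0\le\theta\le1 .
\]
Then the maximum of $F$ on this set is a convex function of $\theta$. The same holds with $|z|\le e^{s_\theta}$ in place of $|z|=e^{s_\theta}$.
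\end{lem}

\pf Extend the affine map to complex arguments. For $|z|=1$ (resp. $|z|\le1$) and $|a|\le1$, the function $\tau\mapsto F(e^{s_\tau}z,e^{\alpha_\tau}a)$ is bounded, continuous and subharmonic on the strip $0\le\re\tau\le1$. Apply the three lines theorem. \qed

\subsection{Propagation along the divisor}\label{sec22}

For an open set $O\subset Z$, put
\[
O[t,\ell]:=\{y\in O\cap Y~|~t\le\sigma(y)\le t+\ell\}.
\]
We say that $O$ \emph{controls} $O'$ if for every $\ell'\ge0$ there are $\ell\ge0$ and $T$ such that, for all $t\ge T$ and all $u$,
\[
u<M_u(t)\ \text{ on } O[t,\ell]\quad\Longrightarrow\quad u<M_u(t)\ \text{ on } O'[t,\ell'] .
\]
This relation is transitive.

\begin{lem}\label{control}
Let $P=\{|z|<1,\ |\zeta|<1\}$ in a boundary chart. If an open set $O$ meets $P\cap D$, then $O$ controls $P$.
\end{lem}

\pf Choose $\zeta_0$ with $|\zeta_0|<1$ and $\varepsilon\in(0,1)$ such that $\{|z|\le\varepsilon,\ |\zeta-\zeta_0|\le\varepsilon\}\subset O$. Let $C_1$ bound $|\varphi|$ on $\{|z|\le1,\ |\zeta|\le4\}$. By Lemma \ref{three}, the function
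\[
L(b,\alpha):=\max\{u~|~|z|=e^{-b},\ |\zeta-\zeta_0|\le e^\alpha\}
\]
is convex on $\{b\ge0,\ \alpha\le\log3\}$. Define $\theta_0\in(0,1)$ by $(1-\theta_0)\log3+\theta_0\log\varepsilon=\log2$. Given $\ell'$, put
\[
\ell:=(\ell'+2C_1+1)/\theta_0,\qquad b_0:=t-C_1-1,\qquad b_1:=b_0+\ell ,
\]
and let $t$ be so large that $e^{-b_0}\le\varepsilon$.

Suppose that $u<M_u(t)$ on $O[t,\ell]$. By \eqref{sigma}, the compact set in the definition of $L(b_0,\log3)$ lies in $V_t$, and the one in the definition of $L(b_1,\log\varepsilon)$ lies in $O[t,\ell]$. Hence
\[
L(b_0,\log3)\le M_u(t),\qquad L(b_1,\log\varepsilon)<M_u(t).
\]
Let $y\in P[t,\ell']$. Its coordinates satisfy $|\zeta-\zeta_0|\le2$ and $1\le-\log|z|-b_0\le\ell'+2C_1+1$. So $-\log|z|=(1-\theta)b_0+\theta b_1$ with $0<\theta\le\theta_0$, and $(1-\theta)\log3+\theta\log\varepsilon\ge\log2$. By convexity,
\[
u(y)\le(1-\theta)L(b_0,\log3)+\theta L(b_1,\log\varepsilon)<M_u(t).
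\]
This proves the lemma. \qed

\vspace{3mm}

\noindent{\bf The proof of Theorem \ref{tube}.} Let $O=\{|z|<1,\ |\zeta|<\delta\}$ in the given chart, and let $C_1$ bound $|\varphi|$ on $\{|z|\le1,\ |\zeta|\le4\}$ in that chart. Cover $D$ by finitely many sets $P_i$ as in Lemma \ref{control}. Since $D$ is connected, that lemma and transitivity show that $O$ controls every $P_i$.

We use this with $\ell'=0$. For large $t$ the sets $P_i$ cover $\{\sigma=t\}$, and $u$ takes the value $M_u(t)$ somewhere on $\{\sigma=t\}$. Therefore there are $\ell$ and $T\ge C_1+1$ such that
\begin{equation}\label{impossible}
\text{for } t\ge T,\ \text{ no } u \text{ satisfies } u<M_u(t) \text{ on } O[t,\ell].
\end{equation}

Put $r_0:=\ell+C_1$. Let $t:=b-r_0\ge T$ and $b_0:=t-C_1-1$. If the hull of $\Theta(b,\delta)$ does not contain $V_t$, then some $u$ satisfies $\max_{\Theta(b,\delta)}u<M_u(t)$. We also have $\Theta(b_0,\delta)\subset V_t$. By Lemma \ref{three}, $u<M_u(t)$ on $\Theta(b',\delta)$ whenever $b_0<b'\le b$. These tubes cover $O[t,\ell]$ by \eqref{sigma}, which contradicts \eqref{impossible}. \qed

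\subsection{A local spray}\label{sec23}

Choose $k\ge1$ such that $T_Z(-\log D)\otimes\OO(kD)$ is generated by global sections $v_1,\dots,v_N$. Dividing by $1_D^k$, we regard them as vector fields on $Y$. They satisfy
\begin{equation}\label{vbound}
|v_i|_g\le Ce^{k\sigma}.
\end{equation}
For $a\in\C^N$, let $\Psi(y,a)$ be the point at time $1$ on the trajectory of $v_a:=\sum a_iv_i$ starting at $y$, when it exists.

\begin{lem}\label{spray}
There is $c_0\in(0,1)$ with the following properties.
\begin{itemize}
\item[\rm(i)] The map $\Psi$ is defined and holomorphic on $\{(y,a)~|~|a|e^{k\sigma(y)}<2c_0\}$, and there $\sigma(\Psi(y,a))\le\sigma(y)+1$.
\item[\rm(ii)] For every $c_1\in(0,c_0]$ there is $c_2>0$ such that, for all $y\in Y$, the set $\{\Psi(y,a)~|~|a|e^{k\sigma(y)}\le c_1\}$ contains the $g$-ball of radius $c_2$ about $y$.
\end{itemize}
\end{lem}

\pf Since the $v_i$ span every tangent space, both statements are standard for $y$ in a compact subset of $Y$. So we may assume that $y$ lies in the part $\{|z|\le e^{-2},\ |\zeta|\le1\}$ of one of finitely many boundary charts. We use $(w,\zeta)$ as coordinates on the unit ball about $y$.

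Write $v_i=e^{kw}\tilde v_i$. In the frame $\partial_w,\partial_\zeta$, the coefficients of the $\tilde v_i$ are holomorphic functions of $(z,\zeta)$ on the whole chart, and they form a matrix of rank $n$ at every point. Put $a':=e^{kw(y)}a$, so that $|a'|$ is comparable to $|a|e^{k\sigma(y)}$. Then
\[
v_a=e^{k(w-w(y))}\sum a'_i\,\tilde v_i
\]
has coefficients $O(|a'|)$ on the unit ball, uniformly in $y$. Hence $\Psi$ is defined for $a'$ in a fixed ball, and it moves $y$ by $O(|a'|)$. As $|d\sigma|_g$ is bounded, this gives (i).

The maps $a'\mapsto\Psi(y,a)-y$ are holomorphic and uniformly bounded on that fixed ball. Their differentials at $0$ lie in a compact set of surjective linear maps. Cauchy's estimates and the inverse function theorem now give (ii), uniformly in $y$. \qed

\section{Wiman--Valiron theory on affine varieties}\label{sec3}

In this section $\Phi:X\to Y$ is an arbitrary holomorphic map. Section \ref{sec31} gives the basic properties of the function $R$. Section \ref{sec32} selects radii near which $R$ is almost linear. In Section \ref{sec33} we show that at these radii the image of $\Phi$ nearly contains a circle around $D$.

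\subsection{The growth function}\label{sec31}

Put $\rho:=\log|\pi|$, so that $U_s=\{\rho\le s\}$. The map $\pi$ is proper, open and surjective. If $v$ is a continuous plurisubharmonic function on $X$, then its maximum over the fibres of $\pi$, denoted by $\pi_*v$, is continuous on $\C^n$. It is plurisubharmonic off the branch locus, and hence everywhere. The same holds when $v$ depends on additional complex variables. By Lemma \ref{three}, it follows that $R$ is convex. It is also nondecreasing and at least $1$. We write $R'$ for its right derivative.

By Hironaka's theorem, $X$ has a smooth projective compactification $\overline X$ with simple normal crossing boundary, such that $\pi$ extends to a morphism $\overline X\to\PP^n$. Since $\pi$ is proper, the boundary is the preimage of the hyperplane at infinity. So each boundary point is the centre of coordinates $(t_1,\dots,t_n)$ in which the boundary is $\{t_1\cdots t_p=0\}$ and
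\begin{equation}\label{rho}
\rho=-\sum_{i=1}^p a_i\log|t_i|+\chi(t),
\end{equation}
with integers $a_i\ge1$ and a smooth function $\chi$.

\begin{lem}\label{algebraic}
If $R'$ is bounded, then $\Phi$ is algebraic.
\end{lem}

\pf A regular function $f$ on $Y$ satisfies $|f|\le Ce^{C\sigma}$. If $R'$ is bounded, then $|f\circ\Phi|\le C(1+|\pi|)^C$. By \eqref{rho}, $f\circ\Phi$ extends meromorphically to $\overline X$, so it is rational. Being holomorphic on the smooth variety $X$, it is regular. Since $Y$ is affine, $\Phi$ is a morphism. \qed

\begin{lem}\label{disc}
There are $c,C>0$ such that, for every $x\in X$ with $\rho(x)$ large enough, there is a holomorphic disc $f:\{|\tau|<c\}\to X$ with $f(0)=x$ and
\[
\rho(f(\tau))\le\rho(x)+\re\tau+C|\tau|^2 .
\]
\end{lem}

\pf The boundary is compact, so it suffices to treat points $x=(t_1,\dots,t_n)$ near the centre of a chart \eqref{rho}. There the number $\lambda:=(a_1-2t_1\,\partial\chi/\partial t_1(x))^{-1}$ satisfies $|\lambda|\le2$. Take $f(\tau)=(t_1e^{-\lambda\tau},t_2,\dots,t_n)$ and apply Taylor's formula to $\chi\circ f$. \qed

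\subsection{Regular radii}\label{sec32}

From now on in this section, $\Phi$ is not algebraic. By Lemma \ref{algebraic}, $R'(s)\to\infty$, and therefore $R(s)/s\to\infty$. Put
\[
\gamma:=\frac1{2n+3}.
\]
The next statement is a form of Borel's growth lemma.

\begin{lem}\label{regular}
There are sequences $s_j\to\infty$ and $\nu_j\to\infty$ such that, with $h_j:=s_j\nu_j^{-\gamma}$,
\[
\nu_j\le R'\le(1+1/j)\,\nu_j\qquad\text{on } I_j:=[s_j-h_j,\ s_j+2h_j].
\]
\end{lem}

\pf Fix $j$, and let $\lambda=1+1/j$ and $t_i=\inf\{t\ge1~|~R'(t)\ge\lambda^i\}$. Then $t_i\to\infty$, and $\lambda^i\le R'<\lambda^{i+1}$ on $[t_i,t_{i+1})$. The product $\prod_i(1+6\lambda^{-i\gamma})$ converges, so there are arbitrarily large $i$ with
\[
t_{i+1}>t_i(1+6\lambda^{-i\gamma}).
\]
Choose such an $i$ with $t_i\ge j$, $\lambda^i\ge j$ and $2\lambda^{-i\gamma}\le1$. Put $\nu_j=\lambda^i$ and $s_j=t_i(1+2\nu_j^{-\gamma})$. Then $s_j\le2t_i$, so $h_j\le2t_i\nu_j^{-\gamma}$ and $I_j\subset[t_i,t_{i+1})$. \qed

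\vspace{3mm}

We fix such sequences. Then $h_j\nu_j\to\infty$, and uniformly for $t,t'\in I_j$ we have
\begin{equation}\label{linear}
R(t)-R(t')=(1+o(1))\,\nu_j\,(t-t')\qquad(j\to\infty).
\end{equation}

\subsection{Circles near the maximum points}\label{sec33}

Consider the images of the points where $\sigma\circ\Phi$ is almost maximal:
\[
W_j:=\{y\in\Phi(U_{s_j+1/\nu_j})~|~\sigma(y)\ge R(s_j)-1\}.
\]

\begin{pro}\label{circle}
After passing to a subsequence, there are a boundary chart and real numbers $b_j=R(s_j)+O(1)$ with the following property. For every $c_2>0$ there is $\delta\in(0,1]$ such that, for all large $j$, every point of $\Theta(b_j,\delta)$ is at $g$-distance less than $c_2$ from $W_j$.
\end{pro}

\pf Choose $x_j\in U_{s_j}$ with $\sigma(\Phi(x_j))=R(s_j)$. Since $R(t)<R(s_j)$ for $t<s_j$, we have $\rho(x_j)=s_j$. Let $f_j$ be the disc through $x_j$ given by Lemma \ref{disc}. For $|\tau|<c\nu_j$, put
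\[
\Gamma_j(\tau):=\Phi(f_j(\tau/\nu_j)),\qquad\psi_j:=\sigma\circ\Gamma_j-R(s_j).
\]
The function $\psi_j$ is smooth and subharmonic, and $\psi_j(0)=0$. By Lemma \ref{disc} and \eqref{linear}, uniformly on compact subsets of $\C$,
\begin{equation}\label{psi}
\psi_j(\tau)\le R\Big(s_j+\frac{\re\tau}{\nu_j}+\frac{C|\tau|^2}{\nu_j^2}\Big)-R(s_j)=\re\tau+o(1).
\end{equation}
So the mean of $\psi_j$ on any fixed circle about $0$ is at most $o(1)$. By Jensen's formula, the integral of $i\partial\bar\partial\psi_j=\Gamma_j^*\beta$ over any fixed disc tends to $0$. That is, the areas of the $\Gamma_j$, as maps to the compact K\"ahler manifold $(Z,\beta)$, tend to zero on every disc.

It follows that the $\Gamma_j$ form a normal family on every disc. Otherwise the Brody--Zalcman rescaling \cite{Brody,Zalcman} would produce a nonconstant entire curve in $Z$ of area zero. Every limit of the $\Gamma_j$ also has area zero, so it is constant. After passing to a subsequence, $\Gamma_j$ converges locally uniformly on $\C$ to a point of $Z$. This point lies in $D$, because $\sigma(\Gamma_j(0))\to\infty$.

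Take a boundary chart centred at this point. On $|\tau|\le5$ we can write $\Gamma_j=(e^{-w_j},\zeta_j)$ with $w_j$ holomorphic and $\zeta_j\to0$. Put $b_j:=\re w_j(0)$. By \eqref{sigma},
\[
b_j=R(s_j)+O(1),\qquad\psi_j=\re\,(w_j-w_j(0))+o(1).
\]
The holomorphic function $w_j(\tau)-w_j(0)-\tau$ vanishes at $0$, and by \eqref{psi} its real part is at most $o(1)$ on $|\tau|\le5$. By the Borel--Carath\'eodory inequality, it tends to $0$ uniformly on $|\tau|\le4$.

Now let $\tau=i\vartheta$ with $\vartheta\in[-4,4]$. Then $\rho(f_j(\tau/\nu_j))\le s_j+16C/\nu_j^2$ and $\psi_j(\tau)=o(1)$. So $\Gamma_j(i\vartheta)\in W_j$ for large $j$. In the coordinates $(w,\zeta)$, this point is $(w_j(0)+i\vartheta+o(1),\,o(1))$. Every point of $\Theta(b_j,\delta)$ has the form $(w_j(0)+i\vartheta,\zeta)$ with $\vartheta\in[-4,4]$ and $|\zeta|\le\delta$. Its $g$-distance from $W_j$ is therefore at most $C\delta+o(1)$. \qed

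\section{The covering theorem and algebraicity}\label{sec4}

In this section we assume \eqref{kappa}, and $\Phi:X\to Y$ is locally biholomorphic. Section \ref{sec41} estimates how far the spray $\Psi$ can be lifted to $X$. Sections \ref{sec42} and \ref{sec43} prove Theorems \ref{covering} and \ref{main}.

\subsection{The thickness of the image}\label{sec41}

Let $\xi_1,\dots,\xi_N$ be the holomorphic vector fields on $X$ defined by $d\Phi(\xi_i)=v_i\circ\Phi$. Each $d\pi(\xi_i)$ is a holomorphic map $X\to\C^n$.

\begin{thm}\label{derivative}
There is a constant $C$ such that, for all $s\ge1$, $0<\eta\le1$ and $1\le i\le N$,
\[
\log|d\pi(\xi_i)|\ \le\ kR(s+\eta)+C\eta^{-2n}\Big(s+\log\frac{R(s+3\eta)}{\eta}\Big)\qquad\text{on } U_s .
\]
\end{thm}

The proof is given in the Appendix. It matters below that the coefficient $k$ here is the same as in Lemma \ref{spray}.

\begin{cor}\label{lift}
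There is a constant $C\ge-\log c_0$ with the following property. For $s\ge1$ and $0<\eta\le1$, put
\[
E(s,\eta):=C\eta^{-2n}\Big(s+\log\frac{R(s+4\eta)}{\eta}\Big).
\]
If $x\in U_s$ and $\log|a|\le-kR(s+2\eta)-E(s,\eta)$, then $\Psi(\Phi(x),a)\in\Phi(U_{s+\eta})$.
\end{cor}

\pf Let $\xi_a=\sum a_i\xi_i$, and apply Theorem \ref{derivative} with $s+\eta$ in place of $s$. If $C$ is large enough, it gives $|d\pi(\xi_a)|\le\eta/2$ on $U_{s+\eta}$. Since $e^s+\eta/2<e^{s+\eta}$, the trajectory of $\xi_a$ starting at $x$ stays in the compact set $U_{s+\eta}$ up to time $1$. Its image under $\Phi$ is the trajectory of $v_a$ starting at $\Phi(x)$. \qed

\subsection{Interpolation between two radii}\label{sec42}

{\bf The proof of Theorem \ref{covering}.} We saw in Section \ref{sec32} that $R(s)/s\to\infty$. Take the subsequence, the chart and the numbers $b_j$ from Proposition \ref{circle}. We choose the constants in the following order.
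\begin{itemize}
\item Put $c_1:=c_0e^{-2k-1}$, and let $c_2$ be given by Lemma \ref{spray}(ii).
\item Let $\delta$ be given by Proposition \ref{circle}, and then $r_0$ by Theorem \ref{tube}.
\item Choose $r>0$ such that $R(s_j)-r+2\le b_j-r_0$ for all $j$.
\end{itemize}
We drop the index $j$. All statements below hold for $j$ large, independently of $u$. Put
\[
\eta:=\nu^{-\gamma}=\frac hs,\qquad s_-:=s-\frac r\nu,\qquad s_+:=s+h,\qquad\theta:=\frac{r+1}{h\nu+r}.
\]
Then $\theta\to0$ and $(1-\theta)s_-+\theta s_+=s+1/\nu$. Since $\eta=o(h)$ and $h\nu\to\infty$, the interval $[s_-,s_++4\eta]$ lies in $I_j$. Define
\[
\alpha_-:=\log c_0-kR(s_-),\qquad\alpha_+:=-kR(s_++2\eta)-E(s_+,\eta),
\]
and $\alpha:=(1-\theta)\alpha_-+\theta\alpha_+$.

\vspace{2mm}
\noindent{\bf The value of $\alpha$.} Since $R'\le2\nu$ up to $s+2h\le3s$, we have $R(s_++4\eta)=O(s\nu)$. Hence
\[
E(s_+,\eta)=O\big(\nu^{2n\gamma}(s+\log\nu)\big)=O\big(s\nu^{(2n+1)\gamma}\big).
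\]
On the other hand $h\nu=s\nu^{(2n+2)\gamma}$, by the choice of $\gamma$. Therefore $\theta E(s_+,\eta)\to0$. By \eqref{linear},
\[
R(s_-)=R(s)-r+o(1),\qquad\theta\big(R(s_++2\eta)-R(s_-)\big)=r+1+o(1).
\]
Substituting into $\alpha=\alpha_-+\theta(\alpha_+-\alpha_-)$, we find that $r$ cancels:
\begin{equation}\label{alpha}
\alpha=\log c_0-k\big(R(s)+1\big)+o(1).
\end{equation}

\noindent{\bf The three circles inequality.} The region $\{(t,\alpha')~|~\alpha'+kR(t)\le\log c_0\}$ is convex, because $R$ is convex. It contains $(s_-,\alpha_-)$ and $(s_+,\alpha_+)$. Given $u$, let $F(x,a):=u(\Psi(\Phi(x),a))$. By Lemma \ref{spray}(i), for $(t,\alpha')$ in this region $F$ is continuous and plurisubharmonic near $U_t\times\{|a|\le e^{\alpha'}\}$. Let $\mu(t,\alpha')$ be its maximum on that set. Lemma \ref{three}, applied to $\pi_*F$, gives
\begin{equation}\label{convex}
\mu(s+1/\nu,\alpha)\le(1-\theta)\,\mu(s_-,\alpha_-)+\theta\,\mu(s_+,\alpha_+).
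\end{equation}

\noindent{\bf The three terms.} Put $M:=M_u(b-r_0)$. By Lemma \ref{spray}(i) and the choice of $r$,
\[
\mu(s_-,\alpha_-)\le M_u\big(R(s_-)+1\big)\le M .
\]
By Corollary \ref{lift}, and because $s_++\eta\le2s$,
\[
\mu(s_+,\alpha_+)\le\max_{\Phi(U_{2s})}u .
\]
For the left side of \eqref{convex}, let $y\in W_j$ and $|a|e^{k\sigma(y)}\le c_1$. Since $\sigma(y)\ge R(s)-1$, \eqref{alpha} gives
\[
\log|a|\le\log c_0-k\big(R(s)+1\big)-1\le\alpha .
\]
By Lemma \ref{spray}(ii), we get $u\le\mu(s+1/\nu,\alpha)$ on the $c_2$-neighbourhood of $W_j$. This neighbourhood contains $\Theta(b,\delta)$ by Proposition \ref{circle}. By Theorem \ref{tube},
\[
M\le\max_{\Theta(b,\delta)}u\le\mu(s+1/\nu,\alpha).
\]

Inequality \eqref{convex} now gives $M\le(1-\theta)M+\theta\max_{\Phi(U_{2s})}u$. Since $\theta>0$, it follows that $M\le\max_{\Phi(U_{2s})}u$. This holds for every $u$. So the hull of $\Phi(U_{2s})$ contains $V_{b-r_0}$, which contains $V_{R(s)-r}$. \qed

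\subsection{Runge embeddings}\label{sec43}

{\bf The proof of Theorem \ref{main}.} Let $\Phi:X\to Y$ be injective and holomorphic, with Runge image $\Omega$. Since the dimensions are equal, $\Phi$ is a biholomorphism onto the open set $\Omega$.

We first check that $K=\Phi(U_s)$ equals its hull. Linear combinations of the components of $\pi$ show that $U_s$ is $\OO(X)$-convex. As $\OO(Y)$ is dense in $\OO(\Omega)$, we get $\widehat K\cap\Omega=K$. So $\widehat K$ is the disjoint union of the compact sets $K$ and $\widehat K\setminus\Omega$. By the Oka--Weil theorem \cite[Chapter V]{Hormander}, the function equal to $0$ near $K$ and to $1$ near $\widehat K\setminus\Omega$ is a uniform limit on $\widehat K$ of elements of $\OO(Y)$. By the definition of the hull, this forces $\widehat K\setminus\Omega$ to be empty.

Suppose that $\Phi$ is not algebraic. Theorem \ref{covering} then gives
\[
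V_{t_j}\subset\Phi(U_{2s_j}),\qquad t_j:=R(s_j)-r,\qquad t_j/s_j\to\infty .
\]
In particular $\Omega=Y$. Let $f$ be a component of $\pi\circ\Phi^{-1}$. Then $|f|\le e^{2s_j}$ on $V_{t_j}$.

Choose a finite morphism $\pi_Y:Y\to\C^n$. Regular functions on $Y$ are integral over the polynomials in $\pi_Y$, so they grow polynomially in $|\pi_Y|$. Applying this to generating sections of a multiple of $\OO(D)$, we get $\sigma\le C(1+\log^+|\pi_Y|)$. The function
\[
t\ \longmapsto\ \max_{|\pi_Y|\le e^t}\log(1+|f|^2)
\]
is convex and nondecreasing. At $t=t_j/C-1$ its value is $O(s_j)=o(t)$, so the function is constant. Hence $|f|$ attains its maximum on $Y$, and $f$ is constant. This applies to every component, so $\pi$ is constant, which is absurd. Thus $\Phi$ is algebraic.

Finally, a bijective morphism of smooth complex varieties is an isomorphism. \qed

\section{Automorphisms and compactifications}\label{sec5}

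Section \ref{sec51} deduces Corollaries \ref{pairs} and \ref{hyper} from Theorem \ref{main}, by standard arguments of birational geometry. Section \ref{sec52} gives the counterexamples mentioned in the introduction.

\subsection{Extension to the boundary}\label{sec51}

We use the following facts from \cite[Chapter 11]{Iitaka}. The space of logarithmic $m$-canonical forms on a smooth variety does not depend on the normal crossing compactification, and such forms pull back injectively under dominant morphisms of varieties of the same dimension. For $Y$ this space is $H^0(Z,m(K_Z+D))$.

Under \eqref{kappa}, some logarithmic pluricanonical form $\omega$ on $Y$ does not vanish identically on $D$, as a section of a multiple of $K_Z+D$. Indeed, suppose that $\omega_0\ne0$ vanishes to order $p>0$ along $D$. For large $l$, the bundle $\OO(lpD)$ has a section $t$ which does not vanish identically on $D$. Take $\omega=t\,(\omega_0/1_D^p)^l$. We fix such an $\omega\in H^0(Z,m(K_Z+D))$ in this subsection.

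\vspace{3mm}

\noindent{\bf The proof of Corollary \ref{pairs}.} (i) By Theorem \ref{main}, the biholomorphism is an algebraic isomorphism. We use it to identify $Z'\setminus D'$ with $Y$. Then $\omega$ is also a section of $m(K_{Z'}+D')$.

Choose a smooth projective birational model $\widetilde Z\to Z'$ on which the valuation $\operatorname{ord}_D$ is given by a prime divisor $F$. Let $a_F$ be the discrepancy of $F$ with respect to $(Z',D')$. As a rational $m$-canonical form, $\omega$ has order $-m$ along $F$. As a section of $m(K_{Z'}+D')$, it has order at least $ma_F$ there. So $a_F\le-1$. Since $Z'$ and $D'$ are smooth, every divisor over $Z'$ other than $D'$ has nonnegative discrepancy \cite[Corollary 2.31]{KM}. Hence $\operatorname{ord}_D=\operatorname{ord}_{D'}$.

It follows that $H^0(Z,lD)=H^0(Z',lD')$ for all $l\ge0$, as spaces of regular functions on $Y$. The two section rings therefore agree, and $1_D$ corresponds to $1_{D'}$. Taking Proj gives the required isomorphism of pairs.

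(ii) By (i), the holomorphic automorphism group of $Y$ is $G=\Aut(Z,D)$. This is a linear algebraic group, because $D$ is ample. The residue of $\omega$ is a nonzero section of $mK_D$, so $D$ is not uniruled. The identity component of $G$ is generated by additive and multiplicative one-parameter subgroups, and thus acts trivially on $D$. Hence the Lie algebra of $G$ lies in $H^0(Z,T_Z\otimes\OO(-D))$. By Wahl's theorem \cite{Wahl}, for $n\ge2$ this space vanishes unless $(Z,\OO(D))\cong(\PP^n,\OO(1))$. That case is excluded by \eqref{kappa}, so $G$ is finite.

(iii) By Theorem \ref{main}, such an open subset would be the image of a dominant morphism $\C^n\to Y$. Then $\omega$ would pull back to a nonzero logarithmic pluricanonical form on $\C^n$, and there is none. \qed

\vspace{3mm}

Corollary \ref{hyper} is the case $Z=Z'=\PP^n$ of (i), since $\OO(K_{\PP^n}+H)=\OO(\deg H-n-1)$.

\subsection{The role of the hypotheses}\label{sec52}

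{\bf Condition \eqref{kappa}.} If $D$ is a hyperplane in $\PP^n$, then $Y=\C^n$ has the transcendental automorphism $(z_1,z_2,\dots)\mapsto(z_1,z_2+e^{z_1},\dots)$.

\vspace{2mm}
\noindent{\bf Smoothness of $D$.} The union $D$ of the coordinate hyperplanes in $\PP^n$ is an ample normal crossing divisor with $K_{\PP^n}+D=0$. Its complement $(\C^*)^n$ has the transcendental automorphism $(z_1,z_2,\dots)\mapsto(z_1,z_2e^{z_1},\dots)$.

\vspace{2mm}
\noindent{\bf Affineness of $X$.} The Riemann--Hilbert map of the $q$-difference sixth Painlev\'e equation is a biholomorphism from its space of initial conditions $S$ onto an affine Segre surface \cite[Propositions 2.6 and 2.7]{Roffelsen}. For generic parameters, the target is the complement of a smooth anticanonical curve in a smooth quartic del Pezzo surface \cite{JR}. So it is one of our varieties $Y$. The surface $S$ is the complement of a divisor with negative semidefinite intersection matrix in a projective rational surface \cite{HSakai}. Hence $S$ is not affine, and the biholomorphism is not algebraic.

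\vspace{2mm}
\noindent{\bf The Runge condition.} The restriction of the same map to an affine open subset of $S$ is an injective holomorphic map from a smooth affine surface to $Y$ which is not algebraic.

\appendix

\section{Appendix: Proof of Theorem \ref{derivative}}

We transfer the problem to $\C^n$ by means of $\pi$. We first bound the derivative of $\Phi$ from above in the mean, and then its Jacobian from below in the mean. Cramer's rule and the sub-mean value inequality turn these into the pointwise estimate. The constants may depend on $\Phi$, but not on $s$ or $\eta$.

\vspace{2mm}
\noindent{\bf Notation.} Let $d=\deg\pi$, and let $\omega\in H^0(Z,m(K_Z+D))$ be nonzero. Choose a nonzero polynomial $Q$ on $\C^n$ which vanishes on the branch locus of $\pi$. After replacing $Q$ by a power, the function
\[
G:=(Q\circ\pi)\,\frac{\Phi^*\omega}{\pi^*(dz_1\wedge\cdots\wedge dz_n)^{\otimes m}}
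\]
is holomorphic on $X$. It is not identically zero, since $\Phi$ is locally biholomorphic.

On $\{Q\neq0\}$, let $\Phi_l$ and $G_l$, $1\le l\le d$, be the local branches of $\Phi\circ\pi^{-1}$ and $G\circ\pi^{-1}$. We measure the norm and the determinant of $d\Phi_l$ with the Euclidean metric on $\C^n$ and the metric $g$ on $Y$, and put
\[
\Lambda:=\max\{1,\|d\Phi_1\|,\dots,\|d\Phi_d\|\}.
\]
The form $\omega$ is bounded with respect to $g$, because it is a section of $(\det T_Z(-\log D))^{-m}$ on the compact manifold $Z$. Therefore
\begin{equation}\label{Gdet}
|G_l|\le C\,|Q|\,|\det d\Phi_l|^m\le C\,|Q|\,\Lambda^{mn}.
\end{equation}

Let $\BB_s\subset\C^n$ be the closed ball of radius $e^s$ about $0$. By an \emph{$(s,\eta)$-ball} we mean a ball of radius $\eta e^s$ with centre in $\BB_s$. Such a ball lies in $\BB_{s+\eta}$, and the concentric ball of twice the radius lies in $\BB_{s+2\eta}$. We write $\langle f\rangle_B$ for the mean of $f$ over a ball $B$. Throughout, $s\ge1$ and $0<\eta\le1$, and
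\[
A:=s+\log\frac{R(s+3\eta)}{\eta}\ \ge1 .
\]
Note that $\log|Q|\le CA$ on $\BB_{s+2\eta}$.

\begin{lem}\label{upper}
For every $(s,\eta)$-ball $B$, we have $\langle\log\Lambda\rangle_B\le\log\big(CR(s+2\eta)/\eta\big)$.
\end{lem}

\pf The function $S:=\sum_l(\sigma\circ\Phi_l)^2$ extends to a continuous plurisubharmonic function on $\C^n$. It satisfies $0\le S\le d\,R(s+2\eta)^2$ on $\BB_{s+2\eta}$. Its Laplacian is a positive measure, and by \eqref{sigmasquare} we have $\Delta S\ge c\sum_l\|d\Phi_l\|^2$ on $\{Q\ne0\}$.

Let $\chi\ge0$ be a smooth function which equals $1$ on $B$, is supported in the doubled ball, and satisfies $|\Delta\chi|\le C(\eta e^s)^{-2}$. Then
\[
c\int_B\sum_l\|d\Phi_l\|^2\le\int\chi\,\Delta S=\int S\,\Delta\chi\le C\,\eta^{-2}R(s+2\eta)^2\operatorname{vol}(B).
\]
So $\langle\Lambda^2\rangle_B\le C\eta^{-2}R(s+2\eta)^2$, and the lemma follows from the concavity of the logarithm. \qed

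\begin{lem}\label{lower}
For every $(s,\eta)$-ball $B$, we have $\big\langle\max_l(-\log|G_l|)\big\rangle_B\le C\eta^{-2n}A$.
\end{lem}

\pf The function $\max_l\log|G_l|$ extends to a plurisubharmonic function on $\C^n$. Apply the sub-mean value inequality on $(s+\eta,\eta)$-balls, and use \eqref{Gdet} and Lemma \ref{upper}. This gives a constant $C_2>0$ such that
\[
\log|G_l|\le C_2A\qquad\text{on }\BB_{s+\eta},\ \text{ for all } l .
\]
The product $H:=\prod_lG_l$ extends to an entire function on $\C^n$. It is not identically zero, because $X$ is connected. The mean of the subharmonic function $\log|H|$ over a ball about $0$ is nondecreasing in the radius, so
\[
\langle\log|H|\rangle_{\BB_{s+\eta}}\ge\langle\log|H|\rangle_{\BB_0}>-\infty .
\]
Hence the function
\[
P:=\sum_l\big(C_2A-\log|G_l|\big)=d\,C_2A-\log|H|
\]
has mean at most $CA$ over $\BB_{s+\eta}$. On that ball each summand is nonnegative, so $P\ge0$ and $P\ge\max_l(-\log|G_l|)$. Since $B\subset\BB_{s+\eta}$ and $\operatorname{vol}(\BB_{s+\eta})/\operatorname{vol}(B)\le(e/\eta)^{2n}$, we obtain $\langle P\rangle_B\le C\eta^{-2n}A$. \qed

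\vspace{3mm}

\noindent{\bf The proof of Theorem \ref{derivative}.} Let $f$ be the maximum of $\log|d\pi(\xi_i)|$ over the fibres of $\pi$. It is a plurisubharmonic function on $\C^n$, or identically $-\infty$, in which case there is nothing to prove. On the $l$-th branch we have $d\pi(\xi_i)=(d\Phi_l)^{-1}(v_i\circ\Phi_l)$. An invertible linear map $L$ between Hermitian spaces of dimension $n$ satisfies $\|L^{-1}\|\le\|L\|^{n-1}/|\det L|$. By \eqref{vbound} and \eqref{Gdet}, on $\BB_{s+\eta}\cap\{Q\neq0\}$ we therefore have
\[
f\ \le\ kR(s+\eta)+(n-1)\log\Lambda+\frac1m\Big(\log|Q|+\max_l(-\log|G_l|)\Big)+C .
\]
Let $z\in\BB_s$, and let $B$ be the $(s,\eta)$-ball about $z$. By the sub-mean value inequality and Lemmas \ref{upper} and \ref{lower},
\[
f(z)\le\langle f\rangle_B\le kR(s+\eta)+C\eta^{-2n}A .
\]
Since $U_s=\pi^{-1}(\BB_s)$, this is the required estimate. \qed

\end{document}
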